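\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\p{\mathbb P}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\cO{\mathcal O}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cJ{\mathcal J}
\def\cD{\mathcal D}
\def\cY{\mathcal Y}
\def\I{\mathcal I}
\def\pt{\mathrm{pt}}
\def\vir{\mathrm{vir}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{On rational threefolds and their forms over non-closed fields}
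\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14E08; Secondary 14C25, 14M22, 14N35, 14P25}
\keywords{Rationality of threefolds, zero-cycles, real forms, Gromov--Witten invariants}

\begin{abstract}
We prove that a geometrically rational smooth projective threefold over a field of characteristic zero is universally $\CH_0$-trivial as soon as its second homology is generated by a chain of rational curves defined over the field. The same holds for the forms of any deformation of a rational threefold. Consequently, one real form with enough real rational curves and disconnected real locus forces every complex threefold in its deformation class to be irrational.
\end{abstract}

\maketitle

\section*{Introduction}

Much of what is known about the locus $\Rat(\mathcal F)$ of rational members of a smooth projective family $\mathcal F$ comes from varieties over non-closed fields. A very general complete intersection of three quadrics in $\p^7$ is not stably rational \cite{HPT}. Those containing a surface of odd degree are rational, because the surface produces a point on a quadric surface over $\C(\p^2)$ (see \cite[Theorem 1.7]{RS}). Behind such constructions lies a classical principle: a geometrically rational surface having enough cycles over the ground field is rational over that field. For instance, it suffices that the surface has a point and that all its curve classes are defined over the field.

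For geometrically rational threefolds, statements of this kind have been proved one family at a time. An intersection of two quadrics in $\p^5$ is rational exactly when it contains a line \cite{HT,BW}. There are similar criteria, in terms of points and of rational curves of low degree, for the other geometrically rational Fano threefolds of geometric Picard number one \cite{KP}. Some condition on curves is needed: a geometrically rational real threefold with trivial Galois action on its Picard group may have disconnected real locus, even when the obstruction from intermediate Jacobian torsors vanishes \cite{FJSVV}.

Here we prove a form of the principle valid for all threefolds. Call a variety over $k$ {\it split} if its second homology is generated by rational curves defined over $k$ and lying in one $R$-equivalence class (Definition \ref{split}). We show that {\it a split geometrically rational threefold over a field of characteristic zero is universally $\CH_0$-trivial}. In fact it is enough that the threefold becomes, over $\C$, {\it deformation equivalent} to a rational one (Theorem \ref{main} and Corollary \ref{georat}). The proof uses neither classification nor the Minimal Model Program.

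Russo and Staglian\`o ask in the Introduction of \cite{RS} whether $\Rat(\mathcal F)$ is empty for the stably irrational Fano families with no known rational member. Read backwards, Theorem \ref{main} is an arithmetic test for this in dimension three. {\it If one split real threefold has disconnected real locus, then all the complex threefolds in its deformation class are irrational} (Corollary \ref{real}). Thus the existence of a smooth real cubic threefold with a real line and two components implies the theorem of Clemens and Griffiths \cite{CG}. The same remark applies to quartics, to intersections of three quadrics in $\p^6$ and to Gushel--Mukai threefolds (Table \ref{tab}). Other deformation invariant obstructions come from the quantum connection \cite{KKPY,CCKKM,CKPZ}. To apply ours, no Gromov--Witten invariant has to be computed.

The starting point of the proof is that there is one line through two points of $\p^3$. Hence a rational threefold $X_0$ has an iterated blow-up on which a genus zero invariant $\langle\pt,\pt\rangle_\beta$ equals $1$. On the other hand, we show that such invariants of a threefold over $k$ are divisible by its torsion order (Theorem \ref{divides}). The centres blown up on $X_0$ need not deform, nor descend to $k$. We replace them by curves over $k$ of very large degree whose classes and genera are $p$-adically close to the original ones. The comparison rests on the blow-up correspondence of Maulik--Pandharipande and Hu--Li--Ruan \cite{MP,HLR}. Rational centres carry stable maps of their own, which we separate by a lexicographic induction.

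We do not prove that a split geometrically rational threefold is rational over $k$, nor that rationality of complex threefolds is deformation invariant. The fourfolds of \cite{HPT,RS} show that Theorem \ref{main} fails in dimension four (Remark \ref{sharp}).

\section{Preliminaries}

Unless otherwise stated, $k$ is a subfield of $\C$, and a threefold over $k$ is smooth, projective and geometrically connected. Two complex threefolds are {\it deformation equivalent} if they are joined by a chain of smooth projective families over connected bases. Deformation equivalence preserves rational connectedness \cite[IV.3.11]{Ko1}.

Put $H(V)=H_2(V(\C),\Z)/\text{torsion}$. If $V$ is geometrically rationally connected, then $H(V)_\Q$ is the space of $1$-cycles on $V_{\bar k}$ modulo numerical equivalence, so the Galois group acts on it. Let $\pi:V'\to V$ be the blow-up of a $k$-point or of a smooth geometrically connected curve, of codimension $c$. Gysin pull-back gives
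\begin{equation}\label{Hblow}
H(V')=H(V)\oplus\Z f,\qquad c_1\cdot f=c-1,
\end{equation}
where $f$ is the class of a line in a fibre of $\pi$ and $c_1$ is the anticanonical class.

\subsection{The torsion order}\label{tor}
Let $V$ be geometrically rationally connected, let $x\in V(k)$ and let $\eta$ be the generic point of $V$. The class $\eta-x\in\CH_0(V_{k(V)})$ has finite order $\Tor(V)$, the {\it torsion order} of $V$ (see \cite{CL}). It is independent of $x$ and is a birational invariant over $k$. It equals $1$ exactly when $V$ is {\it universally $\CH_0$-trivial}, that is, when $\deg:\CH_0(V_K)\to\Z$ is an isomorphism for every field $K\supset k$. This is equivalent to the integral decomposition of the diagonal used in \cite{Vo2,CTP}.

A field is {\it large} if the rational points of a smooth connected variety over it are dense as soon as one exists. The fixed field of a $p$-Sylow subgroup of $\operatorname{Gal}(\bar k/k)$ is large \cite{CT}. By a norm argument, passing to this field does not change the $p$-part of $\Tor(V)$.

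\subsection{Split threefolds}
Recall that two $k$-points are $R$-equivalent if they are joined by a chain of $k$-morphisms from $\p^1_k$, linked at $k$-points.

\begin{defin}\label{split}
For $x\in V(k)$, let $H(V,x)\subseteq H(V)$ be generated by the classes of the $k$-morphisms $h:\p^1_k\to V$ such that $h(0)$ is $R$-equivalent to $x$. We say that $V$ is {\it split} if $H(V,x)=H(V)$ for some $x$. We say that $V$ is {\it split at the prime $p$} if some $H(V,x)$ has finite index prime to $p$.
\end{defin}

In both cases the Galois action on $H(V)_\Q$ is trivial. A variety with $b_2=1$ containing a line over $k$ is split. Every geometrically rationally connected threefold becomes split over a finite extension, by \cite{Vo1,TZ}.

\subsection{Curves with prescribed class modulo $N$}

\begin{lem}\label{curves}
Let $k$ be large and let $V$ be a geometrically rationally connected threefold over $k$. Suppose that $H(V,x)$ has finite index prime to $p$. Let $N>1$ be a power of $p$ and let $\gamma,\gamma'\in H(V)$.
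\begin{enumerate}
\item There is a very free curve $\p^1_k\simeq\Gamma\subset V$ through $x$ with $[\Gamma]\equiv\gamma \bmod N$. Its class can be taken to be an arbitrarily large multiple of a fixed very free class.
\item Given such a $\Gamma$ and integers $b,g\geq1$, there is a smooth geometrically connected $k$-curve $B\subset V$ of genus $g$ through $x$, such that $[B]\equiv\gamma'\bmod N$ and $B\cap\Gamma$ is reduced of length $b$.
\item Let $V'$ be the blow-up of $V$ at $x$, or along a smooth geometrically connected $k$-curve through $x$. If $x'\in V'(k)$ lies over $x$, then $H(V',x')$ has finite index prime to $p$.
\end{enumerate}
\end{lem}

\begin{proof}
We use two standard facts. Since $k$ is large, every $y\in V(k)$ is the image of $0$ under a very free $k$-morphism $\p^1\to V$ (\cite[Theorem 1.4]{Ko2}, \cite{CT}). Next, let $h:C\to V$ be a map from a smooth curve, injective on a finite set $\Sigma\subset C(k)$, with $H^1(h^*T_V(-\Sigma-D))=0$ for every effective $D$ of degree two. Then a general deformation of $h$ fixing $\Sigma$ is an embedding, has general tangent directions at $\Sigma$, and avoids a given curve outside $\Sigma$ \cite[II.1.8, II.3.7]{Ko1}. Such deformations exist over $k$, because $k$ is large.

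Let $S_y\subseteq H(V)/N$ be the set of classes of very free $k$-morphisms sending $0$ to $y$. Composing with $t\mapsto t^N$ shows that $0\in S_y$. Composing with $t\mapsto t^{N+1}$ and deforming shows that every element of $S_y$ is represented by embedded curves with general tangent direction at $y$. We claim:

\smallskip
$(*)$ {\it If $h:\p^1_k\to V$ is a $k$-morphism, $\Sigma\subset\p^1(k)\setminus\{0\}$ is finite and $\theta\in S_{h(0)}$, then there is a very free $k$-morphism $h'$ with $h'|_\Sigma=h|_\Sigma$ and $[h']\equiv[h]+\theta$.}
\smallskip

Indeed, attach to the graph of $h$ in $\p^1\times V$ a vertical very free curve of class $\theta$ over $0$. Attach also vertical very free curves of class $0\bmod N$, in general directions, over many general $k$-points. By \cite[\S 2]{GHS}, if there are enough of them, the Hilbert scheme of curves through the points of the graph over $\Sigma$ is smooth at this comb, and its general nearby point is the graph of a very free morphism. One such point is defined over $k$, which proves $(*)$.

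Thus $S_{h(0)}+[h]\subseteq S_{h(\infty)}$. Applying this to $h(t^N)$ and $h(t^{-N})$, we see that $S_y$ depends only on the $R$-equivalence class of $y$. Hence $S_x$ is stable under adding the generators of $H(V,x)$, and so $S_x=H(V)/N$. Composing with a map $\p^1\to\p^1$ of large degree $\equiv1\bmod N$ and deforming, we obtain (1).

For (2), apply $(*)$ to $\Gamma$, with $\theta=\gamma'-\gamma$ and with $\Sigma$ a set of $b$ points including $x$. We obtain a very free $h'$ of class $\equiv\gamma'$ through these points. Take a curve $C$ of genus $g$ with a $k$-point, hence with infinitely many. Take a map $C\to\p^1$ of large degree $\equiv1\bmod N$ sending $b$ of them onto $\Sigma$. Then $B$ is a general deformation of $C\to\p^1\to V$ fixing these $b$ points.

Finally, the fibre of $V'$ over $x$ is a projective space over $k$, so $f\in H(V',x')$. The strict transforms of general curves as in (1) meet this fibre in $k$-points. By \eqref{Hblow}, $H(V',x')$ maps onto $H(V')/N$, which proves (3).
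\end{proof}

\section{Zero-cycles on spaces of stable maps}

The degree of a virtual class is a sum of degrees of closed points with rational coefficients. In this section we remove the denominators. Integer valued counts were constructed in symplectic geometry by Bai and Xu \cite{BX}, following Fukaya and Ono, and through resolution of singularities by Abouzaid and Bai \cite{AB}. We need an actual zero-cycle over a non-closed field, whose degree is the usual invariant.

\subsection{An integrality criterion}
Let $K$ be a field of characteristic zero. Let $\cM$ be a proper Deligne--Mumford stack over $K$ which is the quotient of a scheme by a reductive group $G$, has projective coarse space $M$, and carries a perfect obstruction theory of virtual dimension zero \cite{BF}. For a finite abelian group $A$, let $\cM^A$ be the stack over $\bar K$ of objects of $\cM$ together with an injection of $A$ into their automorphism group. The $A$-invariant part of the obstruction theory is a perfect obstruction theory on $\cM^A$, as in \cite{GP}. We write $e(F,s)$ for the top Chern class of a bundle $F$, localized on the zero scheme of a section $s$.

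\begin{Proposition}\label{integral}
Suppose that $[\cM^A]^{\vir}=0$ in $\CH_*(\cM^A)_\Q$ for every $A\neq1$. Then $\deg[\cM]^{\vir}$ is the degree of a zero-cycle on $M$ with integer coefficients.
\end{Proposition}

\begin{proof}
{\it Step 1: a global chart.} By Jouanolou's device there is a torsor $J\to M$ under a vector bundle, of rank $b$ say, with $J$ affine. Pull-back gives $\CH_0(M)\simeq\CH_b(J)$. The stack $\cJ=\cM\times_MJ$ is the quotient of an affine scheme by $G$, so vector bundles on it are projective objects. Adding $\Omega_{J/M}$ to the obstruction theory of $\cM$ gives an obstruction theory $\mathbb E$ on $\cJ$. The virtual classes of $\cJ$ and $\cJ^A$ are the pull-backs of those of $\cM$ and $\cM^A$. It suffices to show that the image of $[\cJ]^{\vir}$ in $\CH_b(J)_\Q$ is integral.

Embed the affine scheme equivariantly in a generically free representation of $G$. Its points are stable, so $\cJ$ is a closed substack, with ideal $\I$, of a smooth separated Deligne--Mumford stack $U$ with trivial generic stabilizer and affine coarse space $U_c$. By projectivity, $\Omega_U|_\cJ\to\mathbb L_\cJ$ lifts to $\mathbb E$. Hence $\mathbb E=[F^\vee\to\Omega_U|_\cJ]$, where $F$ is a vector bundle with a surjection $F^\vee\to\I/\I^2$.

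The bundle $F$ is the image of a projector of the bundle associated with a representation of $G$. Lift this projector to an endomorphism over $U$. On $J$ its characteristic polynomial is $t^i(t-1)^j$, and this coprime factorization lifts to an affine \'etale neighbourhood of $J$ in $U_c$. Over this neighbourhood $F$ extends. Now lift $F^\vee\to\I/\I^2$ to $F^\vee\to\I$ and shrink $U_c$ again. We obtain a section $s$ of $F$ with zero scheme $\cJ$, and
$$[\cJ]^{\vir}=e(F,s)\cap[U],\qquad [\cJ^A]^{\vir}=e(F^A,s)\cap[U^A].$$

{\it Step 2: a root stack.} Take a resolution $Y\to U_c$ such that the preimage of the locus with non-trivial stabilizers lies in a simple normal crossing divisor $\sum D_j$. \'Etale locally on $U_c$ we have $U=[U'/G']$ with $G'$ finite, and $U'$ induces a $G'$-torsor on $Y\setminus\bigcup D_j$. Let $r_j$ be the order of its monodromy around $D_j$, and discard the $D_j$ with $r_j=1$. Let $\rho:\cY\to Y$ be obtained by taking the $r_j$-th root $\cD_j$ of each $D_j$. The torsor extends to $\cY$ by Abhyankar's Lemma. Its map to $U'$ extends because $U'$ is finite over $U_c$. This defines a proper birational morphism $\cY\to U$, along which we pull back $F$ and $s$.

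For a non-empty set $I$ of indices, put $\cD_I=\bigcap_{j\in I}\cD_j$. Let $F_I\subseteq F|_{\cD_I}$ be the part invariant under $\prod_{j\in I}\mu_{r_j}$. The restriction of $s$ is a section of $F_I$. Over $\bar K$, each component of $\cD_I$ maps to $U^A$, where $A\neq1$ is the image of this group, and $F_I$ is the pull-back of $F^A$. Both stacks are smooth, so the hypothesis and Gysin pull-back give
\begin{equation}\label{vanish}
e(F_I,s)\cap\alpha=0\qquad\text{for every }\alpha\in\CH_*(\cD_I)_\Q.
\end{equation}
This holds over $K$ too, since the coefficients are rational.

{\it Step 3: descent to $Y$.} Locally on $Y$, the bundle $F$ is a sum of line bundles $\cO(\sum w_j\cD_j)$ with $0\leq w_j<r_j$. Hence $\rho_*F$ is locally free, and $s$ corresponds to a section $s'$ of it. Put $F'=\rho^*\rho_*F$. The map $F'\to F$ is an isomorphism outside $\bigcup\cD_j$. Its image on the open stratum $\cD_I^\circ=\cD_I\setminus\bigcup_{j\notin I}\cD_j$ is $F_I$. We claim that, in the rational Chow group of the zero scheme of $s$,
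\begin{equation}\label{compare}
e(F,s)\cap[\cY]=e(F',s')\cap[\cY]+\sum_{I\neq\emptyset}e(F_I,s)\cap\alpha_I
\end{equation}
for suitable $\alpha_I\in\CH_*(\cD_I)_\Q$.

Let $q:T\to\cY$ be the total space of $F'$, let $\sigma'$ be the tautological section, and let $\sigma$ be its image in $q^*F$. Over $\cD_I^\circ$ the zero scheme of $\sigma$ is a vector subbundle, cut out transversally by $\sigma\in q^*F_I$. By homotopy invariance and the localization sequence, every class on the zero scheme of $\sigma$ which vanishes over $\cY\setminus\bigcup\cD_j$ has the form $\sum e(F_I,\sigma)\cap q^*\alpha_I$. This applies to $e(F,\sigma)\cap[T]-e(F',\sigma')\cap[T]$. Pulling back along $s':\cY\to T$ gives \eqref{compare}.

By \eqref{vanish} and \eqref{compare}, the image of $[\cJ]^{\vir}$ in $\CH_b(J)_\Q$ is the push-forward of $e(\rho_*F,s')\cap[Y]$. This is an integral class, because $Y$ is a scheme.
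\end{proof}

\subsection{Rational curves through two points of a threefold}

\begin{thm}\label{divides}
Let $V$ be a geometrically rationally connected threefold over $k$, with a point $x\in V(k)$ and trivial Galois action on $H(V)_\Q$. Let $\beta\in H(V)$ satisfy $c_1\cdot\beta=4$. Then the genus zero Gromov--Witten invariant $\langle\pt,\pt\rangle_\beta$ of $V_\C$ is an integer divisible by $\Tor(V)$.
\end{thm}

\begin{proof}
Let $K=k(V)$. Let $\cM$ be the stack over $K$ of genus zero stable maps $h:(C,p_1,p_2)\to V_K$ of class $\beta$ with $h(p_1)=\eta$ and $h(p_2)=x$. It is a quotient stack of the kind considered above (see \cite[Appendix A]{GP}), and $\deg[\cM]^{\vir}=\langle\pt,\pt\rangle_\beta$.

Consider a closed point of $M$ with residue field $L$. The quotient of the corresponding curve $C$ by the automorphism group of the stable map descends to $L$, with its two marked points and its map to $V$. It is a tree of rational curves. The components and the nodes of the chain joining the marked points are defined over $L$. Hence $\eta-x$ vanishes in $\CH_0(V_L)$, and $\Tor(V)$ divides $[L:K]$. By Proposition \ref{integral}, it remains to show that $[\cM^A]^{\vir}=0$ for $A\neq1$.

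Let $\mathfrak B$ be the smooth Artin stack of two-pointed prestable curves of genus zero with a faithful action of $A$ fixing the markings. A point of $\cM^A$ is a point $C$ of $\mathfrak B$ with a map $\bar h:\bar C=C/A\to V$. The tangent-obstruction complex relative to $\mathfrak B$ is
$$R\Gamma(C,h^*T_V(-p_1-p_2))^A=R\Gamma(\bar C,\bar h^*T_V(-\bar p_1-\bar p_2)).$$
Fix a component of $\mathfrak B$. After a finite \'etale cover, the nodes of the generic curve $\bar C$ extend to sections. They cut the family $\bar C$ into pieces $\bar C_v$ with smooth generic fibre. Let $\cN$ be a connected component of the resulting cover of $\cM^A$. Let $\beta_v$ be the class of $\bar h|_{\bar C_v}$, and let $n_v$ be the degree of $C\to\bar C$ over $\bar C_v$. Then
$$\sum_v n_v\,(c_1\cdot\beta_v)=4.$$

We map $\cN$, by restriction and stabilization, to a stack $\cN'$ of negative virtual dimension. There are three cases.

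(i) Some $c_1\cdot\beta_v$ is negative. Take $\cN'=\overline{\cM}_{0,0}(V,\beta_v)$. Since $\dim V=3$, its virtual dimension is $c_1\cdot\beta_v<0$.

(ii) All $c_1\cdot\beta_v$ are non-negative and their sum is less than $4$. Take for $\cN'$ the stack of two-pointed stable maps of class $\sum\beta_v$ through $\eta$ and $x$. Its virtual dimension is $\sum c_1\cdot\beta_v-4<0$.

(iii) All $c_1\cdot\beta_v$ are non-negative and their sum is $4$. Then $n_v=1$ whenever $c_1\cdot\beta_v>0$. By stability, $A$ does not act trivially on all the non-contracted components of $C$. So there is also a piece with $\beta_v\neq0$ and $n_v>1$. Therefore one of the nodal sections separates $\bar C$ into two parts of non-zero class. Take for $\cN'$ the stack of pairs of stable maps of these classes, glued at a point, with the markings sent to $\eta$ and $x$. Its virtual dimension is $-1$.

All these obstruction theories are those of mapping stacks over smooth stacks of curves, and $\cN\to\cN'$ is induced by restricting and contracting the universal curves. So they are compatible. Moreover, the map on obstruction spaces is surjective. Indeed, contracting constant components does not change the cohomology, and in case (i) the map
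$$H^1(\bar C,\bar h^*T_V(-\bar p_1-\bar p_2))\longrightarrow H^1(\bar C_v,\bar h^*T_V)$$
is onto. Hence $\cN\to\cN'$ has a perfect relative obstruction theory, and $[\cN]^{\vir}$ is the virtual pull-back of $[\cN']^{\vir}=0$ by \cite[Corollary 4.9]{Ma}.
\end{proof}

\section{Towers of blow-ups and their $p$-adic approximation}

\subsection{The shape of the blow-up formula}
Let $V$ be a complex threefold. An {\it insertion} is a descendant $\tau_j(\gamma)$ with $\gamma\in H(V)_\Q$, of weight $j+1$, or a descendant $\tau_j(\pt)$, of weight $j+2$. For a possibly empty list $w$ of insertions and for $\beta\neq0$, let $\langle w\rangle_\beta$ be the genus zero Gromov--Witten invariant. It vanishes unless $c_1\cdot\beta$ equals the total weight $|w|$.

Let $\pi:V'\to V$ be the blow-up of a point or of a smooth connected curve $Z$, of codimension $c$. For a curve, put $d=\deg N_{Z/V}$. The next statement is the blow-up correspondence of \cite{MP,HLR}. We go through its proof in order to see what the coefficients depend on.

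\begin{Proposition}\label{blowup}
Let $w=(v,v')$ be a list of insertions on $V'$, where $v$ is pulled back from $V$ and $v'$ consists of descendants of $f$. If $\beta'\neq0$ and $c_1\cdot\beta'=|w|$, then
\begin{equation}\label{formula}
\langle w\rangle_{\beta'}=\sum_{a,\,l\geq0}\ \sum_{w_1,\dots,w_l}C(a;w_1,\dots,w_l)\sum_{\beta_1+\dots+\beta_l+a[Z]=\pi_*\beta'}\ \prod_{j=1}^l\langle w_j\rangle_{\beta_j}.
\end{equation}
Here the $\beta_j$ are non-zero, and $a=0$ unless $Z\simeq\p^1$. The lists $w_j$ are formed by distributing the entries of $v$ and adding descendants of $[Z]$ and of $\pt$. The rational coefficient $C$ depends only on $a$, on $v'$, on the way in which the lists are formed, on whether $Z$ is a point, a rational curve or an irrational curve, and on $d$. For irrational curves it is a polynomial in $d$.
\end{Proposition}

\begin{proof}
Let $E$ be the exceptional divisor. Deformation to the normal cone degenerates $V$ to $V'\cup_EP$ and $V'$ to $V'\cup_EP'$, where $P=\p(N_{Z/V}\oplus\cO)$ and $P'=\p(N_{E/V'}\oplus\cO)$. We apply the degeneration formula \cite{Li} to both. We place $v$ on the component $V'$, and the other insertions on the zero section of $P$ or $P'$. The formula is a sum over trees. By induction from the leaves, the odd classes in the diagonal of $E$ do not contribute.

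The relative invariants of $(P,E)$ and $(P',E)$ have the required dependence. For $Z\simeq\p^1$ this is deformation invariance. For an irrational curve all genus zero maps lie in fibres over $Z$, so each invariant is the integral over $Z$ of a universal expression in $c_1(N_{Z/V})$ and the point class.

A {\it contact condition} prescribes a contact of order $m\geq1$ with $E$ along a class $\xi^j\epsilon$. Here $\xi$ is the relative hyperplane class, $0\leq j<c$, and $\epsilon$ is $1$ or, if $Z$ is a curve, its point class. To this condition we attach the insertion $\tau_{c(m-1)+j}(i_*\epsilon)$, where $i:Z\to V$ is the inclusion. For a multiset $\mu$ of contact conditions, let $\tau(\mu)$ be the attached list. Let $R(v|\mu)$ be the series of relative invariants of $(V',E)$, with the class $\beta'$ recorded by $Q^{\pi_*\beta'}$. Since $E\cdot\beta'\geq0$, this series has no constant term. By the dimension formula, its exponents have anticanonical degree $|v|+|\tau(\mu)|$.

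Let $u^a$ record the total degree $a$ over $Z$ of the components mapping to $P$ or $P'$, so that $u=Q^{[Z]}$. The first degeneration gives
\begin{equation}\label{triangular}
\sum_\beta\langle v,\tau(\mu)\rangle_\beta Q^\beta=\sum_{\mu'}C_{\mu\mu'}R(v|\mu')+\cdots,
\end{equation}
where the omitted terms are divisible by $u$ or have degree at least two in the series $R$.

In a displayed term, each component in $P$ lies in a fibre and has a single contact. It carries an insertion, since otherwise its virtual dimension $cm+1$ exceeds $\dim E$. So $\mu'$ has at most as many parts as $\mu$. If it has as many, each component carries exactly one insertion. An insertion with $\epsilon$ the point class confines its component to one fibre, so the corresponding part of $\mu'$ also involves the point class. If no further part of $\mu'$ does, the dimension constraint forces $\mu'=\mu$. Up to positive factors, $C_{\mu\mu}$ is a product of degree $m$ invariants of $(\p^c,\p^{c-1})$ with one contact, namely
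$$\langle\tau_{c(m-1)+j}(\pt)\,|\,\xi^{c-1-j}\rangle_m .$$
These are non-zero by \cite[\S 7]{HLR}.

Thus in each weight $(C_{\mu\mu'})$ is a finite triangular matrix, whose diagonal entries are non-zero and independent of $d$. Treating $u$ as a variable, we solve \eqref{triangular} for the $R$'s by induction on the total degree in $u$ and the $R$'s. The second degeneration expresses the invariants $\langle w\rangle_{\beta'}$ through the $R$'s and $u$. Substitution gives \eqref{formula}, because $\beta'$ is determined by $\pi_*\beta'$ and $c_1\cdot\beta'$.
\end{proof}

\subsection{Formal towers}\label{formal}
Fix a deformation class of complex threefolds. By parallel transport we identify their lattices with a lattice $H_0$, compatibly with $c_1$ and with the invariants $\langle w\rangle_\beta$. Let $\Lambda\subset H_0$ be the monoid generated by the classes for which one of these invariants is non-zero. Its elements are effective on every threefold of the class.

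A {\it pattern} is a sequence of $s$ steps. Each step is labelled ``point'', ``irrational curve'', or ``rational curve of normal degree $d_i$''. We require every rational step to be immediately preceded by an irrational one. Put $H_i=H_0\oplus\Z f_1\oplus\dots\oplus\Z f_i$, and extend $c_1$ as in \eqref{Hblow}.

A {\it parameter} $z$ consists of a class $z_i\in H_{i-1}$ for each curve step and an integer $g_i$ for each irrational step. We require $c_1\cdot z_i=d_i+2$ at rational steps. At irrational steps we set $d_i=c_1\cdot z_i+2g_i-2$. A tower of blow-ups $V_s\to\dots\to V_0$ with the given pattern has a parameter, formed by the classes and the genera of its centres. We now define invariants for every parameter, keeping separate track of the degrees over the rational centres.

A {\it multidegree} of length $i$ is a sequence
$$\delta=(\beta;a_1,m_1;\dots;a_i,m_i)\in\Lambda\times\mathbb N^{2i}.$$
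We put $m_0=c_1\cdot\beta$. We require $a_j=0$ unless step $j$ is rational, and $m_j\equiv m_{j-1}\bmod2$ at point steps. A multidegree has only finitely many decompositions into non-zero multidegrees.

Write $\delta=(\bar\delta;a_i,m_i)$. Starting from $\cl_z(\beta)=\beta$, let $\cl_z(\delta)\in H_i$ be the unique class with $c_1\cdot\cl_z(\delta)=m_i$ and with projection $\cl_z(\bar\delta)+a_iz_i$ in $H_{i-1}$. The map $\cl_z$ is additive.

For $\delta\neq0$, we define numbers $\langle w\rangle_\delta$ by induction on $i$. They are multilinear in the list $w$ of insertions from $H_i$. For $i=0$ they are the given invariants. For $i>0$ they vanish unless $|w|=m_i$, and in that case, with the notation of \eqref{formula} and with $z_i$ in place of the class of the curve,
\begin{equation}\label{formalformula}
\langle w\rangle_\delta=\sum_{l\geq0}\ \sum_{w_1,\dots,w_l}C(a_i;w_1,\dots,w_l)\sum_{\delta_1+\dots+\delta_l=\bar\delta}\ \prod_{j=1}^l\langle w_j\rangle_{\delta_j}.
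\end{equation}
The sum is finite and its range is independent of $z$, because $\delta_j$ determines $|w_j|$. Consequently, for each $\delta$ of length $s$ with $m_s=4$,
$$\Phi_\delta(z):=\langle\pt,\pt\rangle_\delta$$
{\it is a polynomial in $z$ with rational coefficients.}

\begin{lem}\label{sum}
Let $z$ be the parameter of a tower $V_s\to\dots\to V_0$, and let $\gamma\in H_s$ satisfy $c_1\cdot\gamma=4$. Then, on $V_s$,
$$\langle\pt,\pt\rangle_\gamma=\sum_{\cl_z(\delta)=\gamma}\Phi_\delta(z),$$
and the sum is finite.
\end{lem}

\begin{proof}
Fix a norm on $H_0\otimes\R$. There is an ample class $\omega_0$ on $V_0$ with $\omega_0\cdot\beta\geq\|\beta\|$ on $\Lambda$. For a large integer $t$, the class $\omega_i=t\,\pi^*\omega_{i-1}+c_1$ is ample on $V_i$, and
$$\omega_i\cdot\cl_z(\delta)=t\,\omega_{i-1}\cdot\cl_z(\bar\delta)+t\,a_i\,(\omega_{i-1}\cdot z_i)+m_i.$$
By induction, $\omega_i\cdot\cl_z(\delta)\geq\|\beta\|+\sum_j(a_j+m_j)$. Hence $\cl_z$ has finite fibres, and it vanishes only at $0$.

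We claim that $\langle w\rangle_\gamma=\sum_{\cl_z(\delta)=\gamma}\langle w\rangle_\delta$ on $V_i$, for all $w$ and all $\gamma\neq0$. This is clear for $i=0$. For the inductive step, sum \eqref{formalformula} over the fibre of $\cl_z$, and group the terms according to the classes $\beta_j=\cl_z(\delta_j)$. The result is \eqref{formula}.
\end{proof}

\subsection{The decomposition of the diagonal}

\begin{thm}[\bf Forms of deformations of rational threefolds]\label{main}
Let $X$ be a smooth projective threefold over $k\subseteq\C$ such that $X_\C$ is deformation equivalent to a rational threefold. If $X$ is split at $p$, then $p$ does not divide $\Tor(X)$. In particular, if $X$ is split, then it is universally $\CH_0$-trivial over $k$.
\end{thm}

\begin{proof}
By \S\ref{tor} we may assume that $k$ is large. Let $X_0$ be a rational threefold in the deformation class of $X_\C$. By Hironaka's theorem, there is a tower $Y\to X_0$ of blow-ups of points and smooth connected curves, with a birational morphism $Y\to\p^3$. Just before each rational centre, insert the blow-up of a general irrational complete intersection curve. It misses the images of all the later centres, so the new tower still dominates $\p^3$. This tower defines a pattern, which we now fix, and a parameter $z^0$.

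Let $\ell\in H(Y)$ be the pull-back of the class of a line. The line through two general points of $\p^3$ lies in the open set over which $Y\to\p^3$ is an isomorphism. So it gives the only stable map of class $\ell$ through the two points, and this map is unobstructed. By Lemma \ref{sum},
\begin{equation}\label{one}
1=\langle\pt,\pt\rangle_\ell=\sum_{\cl_{z^0}(\delta)=\ell}\Phi_\delta(z^0).
\end{equation}

Suppose that $p$ divides $\Tor(X)$. We shall contradict \eqref{one} by proving that
\begin{equation}\label{claim}
\Phi_\delta(z)\in p\,\Z_{(p)}\qquad\text{for every $\delta$ and every parameter $z$.}
\end{equation}
We use induction on $(a_s,\dots,a_1)\in\mathbb N^s$, which is well ordered lexicographically. Fix $\delta=(\beta;a_1,m_1;\dots;a_s,m_s)$ and $z$. Since $\Phi_\delta$ is a polynomial, there is a power $N>1$ of $p$ such that
\begin{equation}\label{close}
z'\equiv z\bmod N\quad\Longrightarrow\quad\Phi_\delta(z')-\Phi_\delta(z)\in p\,\Z_{(p)}.
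\end{equation}

Let $\omega$ be an ample class on $X$. We construct a tower $V_s\to\dots\to V_0=X$ {\it over $k$}, with the given pattern and with parameter $z'\equiv z\bmod N$. We also require that the degrees $e_i$ of the rational centres, with respect to the pull-back of $\omega$, satisfy
\begin{equation}\label{growth}
e_i>\omega\cdot\beta+\sum_{j<i}a_je_j.
\end{equation}
Each $V_i$ will come with a point $x_i$ such that $H(V_i,x_i)$ has finite index prime to $p$. By Lemma \ref{curves}(3), this persists as long as the next centre contains $x_i$.

At a point step we blow up $x_{i-1}$. At an irrational step not followed by a rational one, Lemma \ref{curves}(2) provides a centre of class $\equiv z_i$ and of positive genus $\equiv g_i$. It remains to treat an irrational step $i-1$ together with a rational step $i$. Write $z_i=\gamma-bf_{i-1}$ with $\gamma\in H_{i-2}$, so that $b=c_1\cdot\gamma-d_i-2$. By Lemma \ref{curves}(1), choose $\Gamma\subset V_{i-2}$ of class $\equiv\gamma$, and of degree so large that \eqref{growth} holds and
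$$b'=c_1\cdot[\Gamma]-d_i-2\geq1.$$
Then $b'\equiv b\bmod N$. By Lemma \ref{curves}(2), choose $B\subset V_{i-2}$ of class $\equiv z_{i-1}$ and positive genus $\equiv g_{i-1}$, meeting $\Gamma$ in $b'$ reduced points. Blow up $B$, and then the strict transform of $\Gamma$, on which we take $x_{i-1}$. This strict transform has class $[\Gamma]-b'f_{i-1}\equiv z_i$, and its normal degree is exactly $d_i$. This completes the construction.

Since $\Tor(V_s)=\Tor(X)$, Theorem \ref{divides} and Lemma \ref{sum} give
\begin{equation}\label{total}
\sum_{\cl_{z'}(\delta')=\cl_{z'}(\delta)}\Phi_{\delta'}(z')\in p\,\Z.
\end{equation}
Let $\delta'=(\beta';a'_1,m'_1;\dots)$ occur in this sum. Pushing forward to $X$, we get
$$\omega\cdot\beta'+\sum a'_je_j=\omega\cdot\beta+\sum a_je_j,\qquad\omega\cdot\beta'\geq0.$$
If $i$ is the largest index with $a'_i\neq a_i$, then \eqref{growth} forces $a'_i<a_i$. In this case $\Phi_{\delta'}(z')\in p\,\Z_{(p)}$ by induction. If $a'_j=a_j$ for all $j$, then projecting successively to $H_{s-1},\dots,H_0$ shows that $\delta'=\delta$. Hence \eqref{total} gives $\Phi_\delta(z')\in p\,\Z_{(p)}$, and \eqref{claim} follows from \eqref{close}.
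\end{proof}

\begin{cor}\label{georat}
Let $X$ be a geometrically rational smooth projective threefold over a field of characteristic zero. If $X$ is split, then it is universally $\CH_0$-trivial.
\end{cor}

\begin{proof}
The threefold, and the finitely many points and curves which split it, are defined over a finitely generated subfield. Embed this subfield in $\C$ and apply Theorem \ref{main}.
\end{proof}

In particular, let $X\to S$ be a morphism of smooth projective complex varieties, with $S$ rational, whose generic fibre is a split geometrically rational threefold. Then the generic point of $X$ is rationally equivalent to a point on a rational section, so $X$ is universally $\CH_0$-trivial. This is the analogue, for zero-cycles and fibres of dimension three, of the constructions recalled in the Introduction.

\begin{rmk}\label{sharp}
A point and a trivial Galois action on $H(X)$ are not enough in Corollary \ref{georat}: there are smooth real intersections of two quadrics in $\p^5$ with two real components (see \cite{HT}). We do not know whether the rational curves in Definition \ref{split} can be replaced by arbitrary curves.

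Theorem \ref{main} is false in dimension four. A very general complete intersection of three quadrics in $\p^7$ contains lines, so it is split, and it deforms to a rational one. Yet it is not universally $\CH_0$-trivial \cite{HPT}. A version for fourfolds must take account of classes of surfaces, such as the surfaces of odd degree in \cite{RS}.
\end{rmk}

\section{Real forms and irrational complex threefolds}

\begin{cor}[\bf Real criterion]\label{real}
Let $X$ be a split smooth projective threefold over $\R$ such that $X(\R)$ is disconnected. Then no complex threefold deformation equivalent to $X_\C$ is rational. In particular, $\Rat(\mathcal F)=\emptyset$ for every smooth projective family $\mathcal F$ over a connected base having $X_\C$ as a fibre.
\end{cor}

\begin{proof}
Real points on different components are not rationally equivalent \cite{CTI}. So $X$ is not universally $\CH_0$-trivial, and Theorem \ref{main} applies.
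\end{proof}

A second component is easy to produce by smoothing an isolated real point.

\begin{Proposition}\label{solitary}
Let $W$ be a smooth projective geometrically connected real fourfold. Let $T\subset W$ be a connected nodal curve with real nodes, whose components are isomorphic to $\p^1_\R$ and generate $H(W)$. Let $L$ be an ample line bundle on $W$ such that $\I_T\otimes L$ is globally generated. Suppose that a real section of $\I_T\otimes L$ is a sum of the squares of four local coordinates near a point $y\in W(\R)\setminus T$. Then every smooth complex member of $|L|$ is irrational.
\end{Proposition}

\begin{proof}
A general section of $\I_T\otimes L$ has smooth zero locus. Outside $T$ this is Bertini's Theorem. Along the smooth locus of $T$ it induces a general section of a generated bundle of rank three, which does not vanish. At a node, $T$ has embedding dimension two.

Let $\Omega\subset W(\R)$ be a small ball around $y$, disjoint from $T$. Perturb the given section to a general real section of $\I_T\otimes L$ which is negative at $y$ and still positive on $\partial\Omega$. Its zero locus $X$ is smooth. It has real points inside $\Omega$ and on $T$, and none on $\partial\Omega$. So $X(\R)$ is disconnected. By the Lefschetz Theorem $H(X)=H(W)$, so $X$ is split. Now apply Corollary \ref{real}.
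\end{proof}

\begin{ex}\label{examples}
Suppose that $W\subset\p^n$ has $b_2=1$, that $T$ is a real line, and that $L=\cO_W(d)$. Let $y$ be a general real point. For $d\geq3$ we use the section $\lambda^{d-2}(\lambda_1^2+\dots+\lambda_4^2)$. Here $\lambda$ is a linear form vanishing on $T$ and not at $y$, and the linear forms $\lambda_i$ give local coordinates at $y$.

For $d=2$ we use $\lambda_1^2+\dots+\lambda_4^2$, with the $\lambda_i$ vanishing on $T$. This is possible when the projection of $W$ from $T$ is generically finite. If $W$ is a del Pezzo fourfold of degree $e$, the divisor defining this projection on $\Bl_TW$ has top self-intersection $e-3$. So the condition holds for $e=4,5$. It fails for $\p^4$ and for the quadric fourfold, whose quadric sections are indeed rational.

The same construction works on $W=\p^2\times\p^2$, with $T$ the union of two incident lines, one from each factor. In suitable coordinates the projection from $T$ is given by $x_2y_0$, $x_2y_1$, $x_2y_2$, $x_0y_2$, $x_1y_2$, $x_1y_1$, and it is birational.
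\end{ex}

Table \ref{tab} collects these examples. We do not claim their irrationality as new: see \cite{CG,IM,Bea} for the classical cases and \cite{CCKKM} for Gushel--Mukai threefolds. They show that results obtained from intermediate Jacobians, birational rigidity and the quantum connection all follow from the topology of one real member of the family.

\begin{table}[htbp]
\centering
\begin{tabular}{|c|c|c|}
\hline
$W$ & $L$ & Family with $\Rat(\mathcal F)=\emptyset$\\
\hline\hline
$\p^4$ & $\cO(3)$ & cubic threefolds\\ \hline
$\p^4$ & $\cO(4)$ & quartic threefolds\\ \hline
quadric in $\p^5$ & $\cO(3)$ & intersections of a quadric and a cubic\\ \hline
del Pezzo fourfold of degree $4$ & $\cO(2)$ & intersections of three quadrics in $\p^6$\\ \hline
del Pezzo fourfold of degree $5$ & $\cO(2)$ & Gushel--Mukai threefolds\\ \hline
$\p^2\times\p^2$ & $\cO(2,2)$ & Verra threefolds\\ \hline
\end{tabular}
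\medskip
\caption{Families with a split real member whose real locus is disconnected.}
\label{tab}
\end{table}

\end{document}
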